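\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\sT}{\mathsf T}
\newcommand{\sN}{\mathsf N}
\newcommand{\ba}{\mathbf a}
\newcommand{\bd}{\mathbf d}
\newcommand{\bp}{\mathbf p}
\newcommand{\br}{\mathbf r}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
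\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1}\ }

\title[Global controllability of the LLG equation]{Small-Time Global Exact Controllability of the Landau--Lifshitz--Gilbert Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Landau--Lifshitz--Gilbert equation on $\TT^2$, driven by a localised magnetic field, is globally exactly controllable to trajectories in arbitrarily small time, provided that the control region contains a non-contractible loop. No smallness is required of the initial state or of the target, and the degree is the only obstruction. We sweep the uncontrolled region with a fast travelling front, which leaves behind a rapidly winding great circle. The axis of this circle is steered through a Cauchy--Riemann equation, and an instability then collapses the solution onto the axis. A Carleman estimate with polynomial loss turns this construction into an exact solution. For an arbitrary control region, we obtain local exact controllability near every trajectory, whatever its energy.
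\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Landau--Lifshitz--Gilbert (LLG) equation governs the direction $m\in\Sp$ of the magnetization in a ferromagnet. Let $\TT^2=(\RR/2\pi\mathbb Z)^2$, and let an external field $u$ act on a non-empty open set $\omega\subseteq\TT^2$. When only the exchange energy is retained, the equation reads
\begin{equation}\label{LLG}
\p_tm=\alpha\big(\Delta m+|\nabla m|^2m\big)+\gamma\,m\times\Delta m+\gamma\,m\times(\chi_\omega u)-\alpha\,m\times(m\times\chi_\omega u).
\end{equation}
Here $\alpha>0$ and $\gamma\in\RR$ are arbitrary, and $\gamma=0$ gives the harmonic map heat flow. A solution with $u=0$ is called \emph{free}. A solution is \emph{strong} if it belongs to $C_tH^1_x\cap L^2_tH^2_x$.

The nonlinearity is energy-critical, and a large solution may concentrate in a short time far from $\omega$. We ask whether a localised field can nevertheless bring every state to every trajectory, as fast as desired.

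\subsection{Literature review}

The closest work is that of Jiao and Tai \cite{JT}. They prove that, for any $\omega$ and $T$, a state of sufficiently small energy can be steered to the final value of any nearby free trajectory. They also reach arbitrary constants from such a state after a sufficiently long time. Under a hemisphere condition they treat large data, using fields that act on the whole torus. Their linear theory builds on the Carleman method of Fursikov and Imanuvilov \cite{FI}; related linear systems are studied in \cite{Fu,FGT}.

For the harmonic map heat flow, Liu \cite{Liu} obtained a local result, and a global one with a field that is not localised. On the circle, Coron and Xiang \cite{CX} proved global controllability to harmonic maps in large time, and small-time controllability between homotopic harmonic maps. The latter uses the linearity of the flow along a geodesic, which is lost when $\gamma\ne0$. Low-mode forcing is considered in \cite{MFH}. Xiang \cite{Xi} showed that boundary controls can prevent some corotational blow-up on the disc, and that corotational controls of a given size cannot prevent all of it. For wave maps on the circle, global controllability is equivalent to homotopy \cite{CKX}.

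Very recently, L\"u and Wang \cite{LW} proved small-time global controllability to trajectories for the one-dimensional cubic heat equation. They also pass through highly oscillating states, but their proof rests on the maximum principle and on counting zeros. We are not aware of a small-time result with a localised control and arbitrary data for \eqref{LLG}, even for $\gamma=0$ on the circle.

\subsection{Main results}

\begin{theorem}[\bf Small-time global exact controllability to trajectories]\label{thm:global}
Assume that $\omega$ contains a loop which is not contractible in $\TT^2$. Let $T>0$, let $m_0\in H^1(\TT^2;\Sp)$, and let $\overline m$ be a free strong solution on some interval $[T_0,T]$, $T_0<T$. The following are equivalent:
\begin{enumerate}
\item $\deg m_0=\deg\overline m(\cdot,T)$;
\item there is $u\in C_c^\infty(\omega\times(0,T);\RR^3)$ such that the strong solution of \eqref{LLG} with $m(\cdot,0)=m_0$ exists on $[0,T]$ and satisfies $m(\cdot,T)=\overline m(\cdot,T)$.
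\end{enumerate}
The solution in \textup{(2)} is smooth for $t>0$.
\end{theorem}

The set $\omega$ may be an arbitrarily thin neighbourhood of a loop of any shape. In particular, every state of degree zero can then be driven to every constant in any time, whether or not its free evolution blows up. The next theorem needs no condition on $\omega$.

\begin{theorem}[\bf Local exact controllability near any trajectory]\label{thm:local}
Let $\omega\neq\varnothing$ be open, let $T>0$, and let $\overline m$ be a free strong solution on $[0,T]$. There is $\varepsilon>0$ with the following property. If $m_0,m_0'\in H^1(\TT^2;\Sp)$ are within $\varepsilon$ of $\overline m(\cdot,0)$ in $H^1$, then the free solution $m'$ issued from $m_0'$ exists on $[0,T]$, and some $u\in C_c^\infty(\omega\times(0,T);\RR^3)$ steers $m_0$ to $m'(\cdot,T)$.
\end{theorem}

The main theorem of \cite{JT} is the case of constant $\overline m$, by Poincar\'e's inequality and rotation invariance. On the circle, the proof of Theorem \ref{thm:global} needs no hypothesis at all.

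\begin{corollary}[\bf The circle]\label{cor:circle}
Consider \eqref{LLG} on $\TT^1$, with any non-empty open $\omega$ and any $T>0$. Every $m_0\in H^1(\TT^1;\Sp)$ can be steered in time $T$ to the final value of every free strong solution.
\end{corollary}

We do not prove Theorem \ref{thm:global} when every loop in $\omega$ is contractible, for instance when $\omega$ is a disc. That case remains open. The loop is used to lift the uncontrolled region to a cylinder, where a planar front can cross it.

The proof follows the philosophy of Coron's return method \cite{Cor}. We construct free solutions on the uncontrolled region, with no boundary condition, and then fill in $\omega$ by a topological argument, in the spirit of the gluing in \cite{CX}. The equation has a travelling front of arbitrary speed. Ahead of the front the solution is almost constant, and behind it the solution winds exponentially fast around a great circle. This front is a relative of the self-similar solutions of Guti\'errez and de Laire \cite{GL1,GL2}, and like them it is defined by a Serret--Frenet system. We use three of its properties.

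First, the front can cross any analytic background, and the axis of the great circle behind it is nearly independent of the state that it has crossed. Second, this axis can be modulated. To leading order it is a holomorphic function of space and time, so it can be made to approximate any map. Third, the winding state has an unstable mode along which it collapses onto its axis. One passage of the front, followed by a collapse, therefore erases the initial state. A second passage produces the target.

The main difficulty is the instability itself. If $K$ is the size of the gradient, errors grow at the rate $K^2$, and the standard Carleman estimate removes them at a cost exponential in $K$. However, the potential of the linearised operator decreases in time in a frame moving at twice the speed of the front. This gives an estimate whose cost is only a power of $K$, so approximate solutions of high finite order are sufficient.

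\subsection{Notation and organisation}

For $\ba\in\RR^3$, let $[\ba]$ be the matrix of $\ba\times\cdot\,$, and let $E=[e_3]$. For $w=w_1+iw_2\in\CC$, let $\Pi w=iw_2$. Scalar products of complex functions are real. After the change of time $t\mapsto(\alpha^2+\gamma^2)t/\alpha$, equation \eqref{LLG} becomes $\cE(m)=-\chi_\omega(u-(u\cdot m)m)$, where
\[
\cE(m):=\Delta m+|\nabla m|^2m-\p_tm-\beta\,m\times\p_tm,\qquad\beta:=-\gamma/\alpha .
\]
We use this normalisation throughout, and set $b=1+i\beta$ and $\alpha_0=\re b^{-1}>0$.

Section \ref{sec:local} contains the local theory and the filling argument. Section \ref{sec:carleman} introduces the front and proves the Carleman estimate. The collapse, the erasure and the modulation of the axis occupy Sections \ref{sec:collapse}, \ref{sec:erase} and \ref{sec:axis}. The main results are proved in Section \ref{sec:proofs}.

\section{Local controllability outside the control region}\label{sec:local}

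\subsection{Moving frames and known results}

A \emph{frame} of $m$ is a map $F$ into $SO(3)$ with $Fe_1=m$. It identifies $T_m\Sp$ with $\CC$ through $Fe_2\mapsto1$ and $Fe_3\mapsto i$. Let
\[
\Psi(v)=(4+|v|^2)^{-1}\big(4-|v|^2,\,4\re v,\,4\im v\big),\qquad v\in\CC,
\]
and define $\cE_F(v)\in\CC$ by $\cE(F\Psi(v))=F\Psi'(v)\cE_F(v)$. Since $\Psi$ is conformal and preserves orientation,
\begin{equation}\label{EF}
\cE_F(v)=\Delta v-b\,\p_tv-\frac{2\bar v\sum_j(\p_jv)^2}{4+|v|^2}+\Psi'^\dagger\big(2F^{-1}\nabla F\cdot\nabla\Psi+F^{-1}\Delta F\,\Psi\big)-b\,\Psi'^\dagger\big(F^{-1}\p_tF\,\Psi\big).
\end{equation}
Here $\Psi=\Psi(v)$, and $\Psi'^\dagger$ is the left inverse of $\Psi'(v)$ that vanishes on $\Psi(v)$. The equation for $v$ is thus semilinear.

Write $F^{-1}\p_jF=[(A_j,-\im q_j,\re q_j)]$ and $D_j=\p_j+iA_j$ for $j=0,1,2$, with $\p_0=\p_t$. Then $q_j$ represents $\p_jm$, and $\cE_F(0)=D_1q_1+D_2q_2-bq_0$. The linearisation of $\cE_F$ at $0$ is
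\begin{equation}\label{LF}
\cL_Fv=D_1^2v+D_2^2v-bD_0v+\tfrac12\sum_{j=1}^2\big(|q_j|^2v-q_j^2\bar v\big).
\end{equation}

Besides the standard $L^p$ and Schauder theory for $b\p_t-\Delta$, we use three known results.

\step{(K1)} Every datum in $H^1(\TT^2;\Sp)$ has a unique free strong solution for a short time, and strong solutions are smooth for $t>0$. The lifespan and the bounds at positive times are controlled by the energy and by a radius on which the local energy is small \cite{St,GH,Ha}. By compactness and uniqueness, it follows that if a free strong solution exists on $[0,T]$, then so do those with $H^1$-close data, and they are close to it in $C^k(\TT^2\times[t_0,T])$ for any given $k$ and $t_0>0$.

\step{(K2)} A smooth free solution on a flat torus is real-analytic in $(x,t)$ for $t>0$. This is the parameter trick of \cite{An,ES}: the map $m(x+ta,\lambda t)$ solves a quasilinear parabolic problem that depends analytically on $(a,\lambda)$.

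\step{(K3)} Let $n\ge1$, let $\omega_0\subseteq\TT^n$ be open and non-empty, and let $T\le1$. Consider $b\p_tv=\Delta v+B\cdot\nabla v+B_0v+\chi_{\omega_0}h$ on $\TT^n$, where the real $2\times2$ matrix coefficients are bounded by $M$. Every $v(0)\in L^2$ can be steered to $v(T)=0$ with $\|h\|_{L^\infty}\le e^{C/T}\|v(0)\|_{L^2}$, where $C=C(M,\omega_0,\beta)$ \cite[Proposition 3.1]{JT}.

\subsection{Reachability on the uncontrolled region}

Fix a smooth open disc or annulus $\mathcal A\subset\subset\omega$, and let $\Sigma=\TT^2\setminus\mathcal A$. For smooth maps $f,g$ defined near $\Sigma$, we write \emph{$f\leadsto g$ in time $T$} if, for some open $U\supset\Sigma$, there is a smooth free solution on $U\times[0,T]$ going from $f$ to $g$. Such solutions can be concatenated, because the equation determines all time derivatives.

\begin{lemma}[\bf Quantitative local controllability]\label{lem:local}
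Let $U\supset\Sigma$ be open, $M>0$ and $\delta\in(0,1)$. There is $C>0$ such that the following holds for all $T\le1$. Let $\overline m$ be a smooth free solution on $U\times[0,T]$ with a smooth frame $F$ satisfying $\|F\|_{C^2}\le M$. If $f$ is smooth and $\|f-\overline m(0)\|_{C^\delta(U)}\le e^{-C/T}$, then $f\leadsto\overline m(T)$ in time $T$.
\end{lemma}

\begin{proof}
Write $f=F(0)\Psi(v_0)$ and $\cE_F(v)=\Delta v-b\p_tv+g(x,t,v,\nabla v)$. Then $g(x,t,0,0)=0$, and $g$ is at most quadratic in $\nabla v$. Take $\zeta\in C_c^\infty(U)$ equal to $1$ near $\Sigma$, and a disc $\omega_0\subset\subset\mathcal A$. It is enough to steer
\[
b\p_tv=\Delta v+\zeta g(x,t,v,\nabla v)+\chi_{\omega_0}h,\qquad v(0)=\zeta v_0,
\]
to zero on $\TT^2$. Indeed, $F\Psi(v)$ is then a free solution near $\Sigma$, and it is smooth there by interior regularity.

Take $h=0$ on $[0,T/2]$. As $t^{\delta-1}$ is integrable, Duhamel's formula gives a solution with $\|v(t)\|_\infty+t^{(1-\delta)/2}\|\nabla v(t)\|_\infty\lesssim\|\zeta v_0\|_{C^\delta}$. Maximal regularity then gives $\|v(T/2)\|_{W^{2-2/5,5}}\lesssim T^{-2}\|\zeta v_0\|_{C^\delta}$.

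On $[T/2,T]$ we argue as in \cite{JT}. Write $\zeta g=B(v)\cdot\nabla v+B_0(v)v$, where the coefficients depend continuously on $(v,\nabla v)$. Freeze them at an element $z$ of the unit ball of $C([T/2,T];C^1)$. To $z$, associate the set of solutions that vanish at time $T$ and whose controls obey the bound in (K3). This set is non-empty and convex. It is bounded by $e^{C'/T}\|\zeta v_0\|_{C^\delta}$ in $W^{2,1}_5$, which embeds compactly in $C([T/2,T];C^1)$. The graph is closed by weak-star compactness of the controls. For $C$ large, Kakutani's theorem gives a fixed point.
\end{proof}

\begin{lemma}[\bf Filling in the control region]\label{lem:fill}
Let $m^0$ and $m^1$ be smooth free solutions of the same degree on $\TT^2\times[t_0-\tau,t_0]$ and $\TT^2\times[t_1,t_1+\tau]$. If $m^0(t_0)\leadsto m^1(t_1)$ in time $t_1-t_0$, then a control in $C_c^\infty(\omega\times(t_0-\tau,t_1+\tau))$ steers $m^0(t_0-\tau)$ to $m^1(t_1+\tau)$ through a smooth solution.
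\end{lemma}

\begin{proof}
Let $I=(t_0-\tau/2,t_1+\tau/2)$. The three solutions define a smooth map $m$ near the complement of $\mathcal A\times I$. By Stokes' theorem on $\Sigma\times I$, its degree on the boundary of the connected $3$-manifold $\overline{\mathcal A\times I}$ is $\pm(\deg m^1-\deg m^0)=0$. Hopf's extension theorem extends $m$ continuously over $\mathcal A\times I$. The extension can be smoothed without changing $m$ outside $\mathcal A\times I$. Take $u=-\cE(m)$.
\end{proof}

\section{The Carleman estimate along a travelling front}\label{sec:carleman}

\subsection{The front and the scaled variables}

Assume that $\omega$ contains a non-contractible loop. It then contains a smooth simple one, and we take for $\mathcal A$ a thin tubular neighbourhood of it. The complement $\Sigma$ is an annulus. A slightly larger open annulus $U_0\supset\Sigma$ lifts isometrically to a flat cylinder with coordinates $(\bar x,\bar y)\in\RR\times\RR/\ell\mathbb Z$. We may assume that $\overline{U_0}\subset\{0<\bar x<L\}$, with $L\ge1$.

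Let $c\to\infty$ be the speed of the front, and let $4Lc\le R\le c^{3/2}$. Put $\ep=1/c$ and $\Lambda=e^R$. The original variables are now denoted by $(\bar x,\bar y,\bar t)$, and the scaled ones are defined by
\[
\bar x=\ep(x-R),\qquad\bar y=\ep y,\qquad\bar t=\ep^2t,\qquad\xi=x+t,\qquad\theta=e^\xi .
\]
This scaling preserves free solutions. We work on the sets
\[
Q_r=\{R-r<x<R+Lc+r,\ \ y\in\RR/\ell c\mathbb Z,\ \ -3R-r<t\le0\},\qquad r=0,1,2,
\]
on which $\Lambda^{-3}\le\theta\lesssim\Lambda^{5/4}$. Exponents written $\Lambda^C$ never depend on the order of the approximations below. Multiplicative constants may do so, and they are absorbed by taking $c$ large.

Let $F_0(\xi)$, with columns $\Gamma,\sT,\sN$, solve
\begin{equation}\label{F0}
F_0^{-1}F_0'=[(\beta,0,\theta)].
\end{equation}
For the frame $F_0(x+t)$ we have $q_0=q_1=\theta$, $A_0=A_1=\beta$ and $q_2=A_2=0$. Hence $D_1q_1=bq_0$, and $\Gamma(x+t)$ is a free solution. The limit $p=\Gamma(-\infty)$ exists, and $|\Gamma-p|\le\theta$.

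In the variable $\theta$, equation \eqref{F0} reads $dF_0/d\theta=F_0(E+\beta\theta^{-1}[e_1])$. The eigenvalues of $E$ are distinct, and $[e_1]$ has no diagonal part in an eigenbasis of $E$. By the theory of irregular singular points \cite[Chapter 5]{CL}, we can normalise $F_0$ so that
\begin{equation}\label{F0as}
F_0=e^{\theta E}\widetilde F(\xi),\qquad\p_\xi^j(\widetilde F-I)=O(\theta^{-1})\quad\text{as $\xi\to+\infty$, for all $j\ge0$}.
\end{equation}
Thus $\Gamma$ winds around the great circle with axis $e_3$. Formula \eqref{LF} gives
\begin{equation}\label{P}
P:=\theta^{-1}\cL_{F_0}\theta=\Delta-bX+\theta^2\Pi,\qquad X:=\p_t-2\p_x .
\end{equation}
The key fact is that $X\theta=-\theta$.

\subsection{A right inverse with polynomial loss}

Let $\varphi$ be a quadratic polynomial in $x+2t$, so that $X\varphi=0$. The adjoint of $P$ is $P^*=\Delta+\bar bX+\theta^2\Pi$. As in \cite{JT}, we split $e^\varphi P^*e^{-\varphi}=P_s+P_a$ into its symmetric and skew parts,
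\[
P_s=\Delta+\varphi'^2-i\beta X+\theta^2\Pi,\qquad P_a=X-2\varphi'\p_x-\varphi''.
\]
The term $i\beta X$ commutes with $P_a$. Computing the remaining commutators, we find for $z\in C_c^\infty$ that
\begin{equation}\label{carleman}
\|(P_s+P_a)z\|^2=\|P_sz\|^2+\|P_az\|^2+\int4\varphi''|\p_xz|^2+4\varphi'^2\varphi''|z|^2+(2+4\varphi')\theta^2z_2^2 .
\end{equation}

\begin{lemma}[\bf Right inverse]\label{lem:inverse}
There are $\delta_1,C>0$ with the following property. Let $\widetilde P=P+B\cdot\nabla+B_0+\theta B_1\Pi$ on $Q_1$, where $B$ and $B_1$ are complex and $B_0$ is real-linear. Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $B_1$ is real and $|B|+|\operatorname{div}B|+|B_0|+|B_1|\le\delta_1R^{-1/2}$;
\item[(b)] $B,B_0,B_1$ vanish for $t\le-1$, and $|B|+|B_0|+|B_1|\le\delta_1$.
\end{enumerate}
Then, for $c$ large, $\widetilde P$ has a right inverse on $L^2(Q_1)$ of norm at most $\Lambda^C$.
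\end{lemma}

\begin{proof}
\step{Step 1. Case (a):} Take $\varphi=(x+2t+7R)^2/(2R)$. On $Q_2$ we have $1\le\varphi'\le9$, $\varphi''=1/R$ and $\varphi\le41R$. By \eqref{carleman}, the norms of $P_sz$, $P_az$, $z$, $\p_xz$ and $\theta z_2$ are bounded by $CR^{1/2}\|(P_s+P_a)z\|$. So is the norm of $Xz$, by the definition of $P_a$. The identity
\[
\|\nabla z\|^2=-\langle P_sz,z\rangle+\|\varphi'z\|^2-\beta\langle iXz,z\rangle+\|\theta z_2\|^2
\]
then gives
\[
\|z\|+\|\nabla z\|+\|\theta z_2\|\le CR^{1/2}\|e^\varphi P^*e^{-\varphi}z\| .
\]
The conjugated adjoint of $\widetilde P-P$ is bounded by $C\delta_1R^{-1/2}$ times the left-hand side, so it can be absorbed. Hence $\|z\|\le\Lambda^C\|\widetilde P^*z\|$ for test functions supported in the interior of $Q_1$. The Riesz representation theorem gives the right inverse.

\step{Step 2. Reduction in case (b):} Step 1 applies to $P$ on $Q_2$. With interior estimates, it gives a solution of $Pw=f$ such that $w$ and $\nabla w$ are bounded by $\Lambda^C\|f\|$ in $L^2(Q_1)$. The error $(\widetilde P-P)w$ is supported in $Q'=Q_1\cap\{t\ge-1\}$. It therefore suffices to treat sources supported in $Q'$. We extend them by zero to the whole cylinder for $t\le0$.

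\step{Step 3. Sources supported in $Q'$:} Let $w^1$ be the real solution of $(\Delta-X)w^1=f_1$ that vanishes for $t\le-1$. Conjugation by $\theta$ keeps the coefficients constant, and the time interval has length one. Hence $\theta^{-1}(w^1,\nabla w^1,Xw^1)$ is bounded in $L^2$ by $C\|f/\theta\|$.

It remains to solve $Pw^2=ig$, where $g=f_2+\beta Xw^1$ is real. By \eqref{carleman} with $\varphi=0$,
\[
|\langle ig,z\rangle|\le\|g/\theta\|\,\|\theta z_2\|\le\|g/\theta\|\,\|P^*z\| .
\]
So there is a solution, linear in $g$, with $\|w^2\|\le\|g/\theta\|$. Let $\zeta$ be a cut-off equal to $1$ on $Q'$ and supported where $\theta\ge1$. Multiply the equation by $b^{-1}\zeta^2\theta^{-2}\overline{w^2}$ and take the real part. The boundary term at $t=0$ has the favourable sign, and we obtain $\|\theta^{-1}\nabla w^2\|_{L^2(Q')}\le C\|g/\theta\|$.

The function $w=w^1+w^2$ solves $Pw=f$, and $\Pi w=\Pi w^2$. Therefore $\|\theta^{-1}(\widetilde P-P)w\|_{L^2(Q')}\le C\delta_1\|f/\theta\|$. A Neumann series completes the proof.
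\end{proof}

\section{Collapse of a winding state onto its axis}\label{sec:collapse}

We consider families of frames $F$ on $Q_1$, indexed by $c\to\infty$, with the following properties for some $C_0$ and $N$.
\begin{enumerate}
\item[(H1)] $\|F\|_{W^{2,\infty}}\le\Lambda^{C_0}$ and $|\cE(Fe_1)|\le\Lambda^{-N}$.
\item[(H2)] $\cL_F$ has a right inverse on $L^2(Q_1)$ of norm at most $\Lambda^{C_0}$.
\item[(H3)] For $t\ge-1$ we have $F=\cS(x,y,t)\,e^{\theta E}\,G(\theta,x,y,t)$. Here $\cS$ and $G$ take values in $SO(3)$, and $G$ is $2\pi$-periodic in its first argument $\vartheta$. For derivatives $\p^j$ in $(\vartheta,x,y)$ and $j+l\le N$,
\[
|\p^j\p_t^l\cS|+\theta\,|\p^j\p_t^l(G-I)|\le\Lambda^{o(1)}\theta^l .
\]
\end{enumerate}
We call $\cS e_3$ the \emph{axis} of $F$.

\begin{proposition}[\bf Collapse]\label{prop:collapse}
There is $\delta_0=\delta_0(\beta)>0$, and for every $C_0$ there is $N$, such that the following holds. Under \textup{(H1)--(H3)} and for $c$ large, there is a smooth free solution $m$ on $Q_0$ with
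\begin{align*}
&|m-Fe_1|+|\nabla(m-Fe_1)|\le\Lambda^{-1}&&\text{for }t\le-1,\\
&|m-\cS e_3|\le\Lambda^{-\delta_0},\qquad|\nabla m|\le\Lambda^2&&\text{for }t=0 .
\end{align*}
\end{proposition}

\begin{proof}
\step{Step 1. The model collapse:} Consider the free equation with space variable $\vartheta\in\TT^1$ and time $\sigma$. It has the solution
\[
\big(\cos\phi\cos(\vartheta+\varpi),\ \cos\phi\sin(\vartheta+\varpi),\ \sin\phi\big),\qquad\tan\phi=e^{\alpha_0\sigma},\quad\varpi=\beta\alpha_0\int_{-\infty}^\sigma\sin\phi .
\]
Indeed, in the frame (east, north) the equation reads $b(\varpi'\cos\phi+i\phi')=i\sin\phi\cos\phi$. Write this solution as $e^{\vartheta E}\Psi(W_0(\sigma))$, and let $\mathcal H=\cE_{e^{\vartheta E}}$ in these variables. Then $\mathcal H(W_0)=0$. All derivatives of $W_0$, including $W_0$ itself, are bounded and are $O(e^{\alpha_0\sigma})$ as $\sigma\to-\infty$.

The coefficients of $\mathcal H'(W_0)$ depend only on $\sigma$. As $\sigma\to-\infty$ they converge exponentially to those of $\p_\vartheta^2-b\p_\sigma+\Pi$. On the $k$-th Fourier mode, $b^{-1}(\p_\vartheta^2+\Pi)$ has trace $\alpha_0(1-2k^2)$ and determinant $\alpha_0k^2(k^2-1)$. Its spectrum therefore consists of $\alpha_0$ and of points with non-positive real part.

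Put $\kappa=\alpha_0/2$. Near $\sigma=-\infty$, we solve $\mathcal H'(W_0)W=f$ backwards on the unstable mode and forwards on the others, and we treat the decaying coefficients by a Neumann series. We then continue forwards in $\sigma$. This defines a linear solution operator which commutes with $\p_\vartheta$ and preserves the bound $O(e^{\kappa\sigma})$ on all derivatives for $\sigma\le0$. By the energy estimate, there is $\mu=\mu(\beta)\ge1$ such that it also preserves the bounds $O(e^{j\mu\sigma})$ for $\sigma\ge0$, for each $j\ge1$.

\step{Step 2. Approximate collapse:} Put $K=e^x$, $\sigma_*=R/(2\mu)$ and $\sigma=K^2t+\sigma_*$. We look for $v=W(\theta,\sigma,x,y)$, with $W$ periodic in its first argument. On such functions, $\p_x$ and $\p_t$ act as
\[
\theta\p_\vartheta+2(\sigma-\sigma_*)\p_\sigma+\p_x\qquad\text{and}\qquad K^2\p_\sigma+\theta\p_\vartheta .
\]
For $-3R^2\le\sigma\le\sigma_*$ we have $\theta/K=1+O(R^2K^{-2})$. By (H3),
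\begin{gather*}
F^{-1}\p_xF=KE+O(\Lambda^{o(1)}),\qquad F^{-1}\p_yF=O(\Lambda^{o(1)}),\\
F^{-1}\Delta F=K^2E^2+O(\Lambda^{o(1)}K),\qquad F^{-1}\p_tF=O(\Lambda^{o(1)}K).
\end{gather*}
Since $K\gtrsim\Lambda$, formula \eqref{EF} gives
\[
K^{-2}\big(\cE_F(v)-\cE_F(0)\big)=\mathcal H(W)+\Lambda^{-1}\cN(W).
\]
Here $\cN$ is a nonlinear differential operator of order two in $(\vartheta,\sigma,x,y)$, with $\cN(0)=0$. Its coefficients, and their derivatives up to order $N-2$, are $O(\Lambda^{o(1)})$. We cut these coefficients off between $\sigma=-3R^2$ and $\sigma=-2R^2$.

Keep $\cN$ fixed, insert $W=\sum_{j\le J}\Lambda^{-j}W_j$, and expand in the explicit powers of $\Lambda^{-1}$. For $j\ge1$ we get $\mathcal H'(W_0)W_j=f_j$. The source $f_j$ is a sum of products of derivatives of $W_1,\dots,W_{j-1}$, of total index at most $j$. Its terms of index zero vanish with $W_0$. If $N$ is large in terms of $J$, Step 1 shows by induction that $W_j$, with as many derivatives as needed, is
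\[
O(\Lambda^{o(1)}e^{\kappa\sigma})\ \text{ for }\sigma\le0,\qquad O(\Lambda^{o(1)}e^{j\mu\sigma})\ \text{ for }0\le\sigma\le\sigma_* .
\]
Note that $\Lambda^{-1}e^{\mu\sigma_*}=\Lambda^{-1/2}$. Cut $W$ off between $\sigma=-2R^2$ and $\sigma=-R^2$, where it is smaller than every power of $\Lambda^{-1}$. We obtain a function $v_a$ that vanishes for $t\le-1$ and satisfies
\begin{equation}\label{va}
|\cE_F(v_a)|\lesssim\Lambda^{-N}+\Lambda^{3-J/2},\qquad|v_a|+K^{-1}|\nabla v_a|\lesssim\min(1,e^{\kappa\sigma}).
\end{equation}
At $t=0$ we have $|F\Psi(v_a)-\cS e_3|\lesssim e^{-\alpha_0\sigma_*}+\Lambda^{-1/2+o(1)}$. We take $\delta_0=\alpha_0/(4\mu)$.

\step{Step 3. A right inverse for $\cE_F'(v_a)$:} Extend sources by zero from $Q_0$ to $Q_1$, and apply (H2). Then apply interior $L^p$ estimates on cylinders of size $\Lambda^{-C}$. This gives a right inverse of $\cL_F$ from $L^\infty(Q_0)$ to $W^{2,1}_5(Q_0)\subset C_tC^1_x$, of norm at most $\Lambda^{C_1}$.

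By \eqref{va}, $\mathcal D=\cE_F'(v_a)-\cL_F$ is a first-order operator with coefficients $O(\Lambda^3e^{\kappa\sigma})$. Let $\sigma_1=(C_1+4)R/\kappa$. A Neumann series gives a right inverse $\mathcal G_1$ of $\cL_F+\chi_{\{\sigma<-\sigma_1\}}\mathcal D$, of norm at most $2\Lambda^{C_1}$.

The remaining error is a source $f$ supported in $Q_0\cap\{\sigma\ge-\sigma_1\}$, where $|t|\le(\sigma_1+\sigma_*)\Lambda^{-2}$. We solve $\cE_F'(v_a)v=f$ forwards in time on $Q_1$, with zero initial and lateral data. On this short time interval,
\[
\cE_F'(v_a)v=\Delta v-b\p_tv+O(K)\nabla v+O(K^2)v,\qquad\p_t\sigma=K^2,\qquad|\p_x\sigma|=2K^2|t|=o(K).
\]
Multiply the equation by $b^{-1}e^{-2\mu'\sigma}\bar v$, with $\mu'$ a large constant. The term $\mu'K^2|v|^2$ absorbs the lower-order terms, so $\|e^{-\mu'\sigma}v\|\le\|e^{-\mu'\sigma}f\|$. Hence $\|v\|\le e^{\mu'(\sigma_1+\sigma_*)}\|f\|\le\Lambda^C\|f\|$, and interior estimates apply again.

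Combining this forward solution with $\mathcal G_1$, we obtain a right inverse $\mathcal G:L^\infty(Q_0)\to W^{2,1}_5(Q_0)$ of $\cE_F'(v_a)$. Its norm is at most $\Lambda^{C_2}$, with $C_2$ independent of $J$ and $N$.

\step{Step 4. Fixed point:} By \eqref{EF}, the remainder $\mathcal Q(w)=\cE_F(v_a+w)-\cE_F(v_a)-\cE_F'(v_a)w$ involves only $w$ and $\nabla w$. On the ball of radius $r\le1$ of $C_tC^1_x$, it is Lipschitz into $L^\infty$ with constant $\Lambda^Cr$. Choose $J$, and then $N$, large. By \eqref{va}, the map $w\mapsto-\mathcal G(\cE_F(v_a)+\mathcal Q(w))$ is a contraction on a ball of radius $\Lambda^{-C_3}$, where $C_3$ is as large as we wish. Its fixed point gives a free solution $m=F\Psi(v_a+w)\in W^{2,1}_5(Q_0)$. This solution is smooth by interior regularity, and it has the stated properties.
\end{proof}

\section{Erasing the initial state}\label{sec:erase}

Let $\TT'=\RR/L\mathbb Z\times\RR/\ell\mathbb Z$.

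\begin{proposition}[\bf A front over an arbitrary background]\label{prop:erase}
Let $\overline m=\overline\cR p$ be a free solution on $\TT'$ for $\bar t$ near $0$, where $\overline\cR$ is a real-analytic map into $SO(3)$. Let $R=\lambda c$, with $\lambda\in L\mathbb N$ and $\lambda\ge4L$. For every $N$ there is a family of frames satisfying \textup{(H1)--(H3)}, with $C_0=C_0(\beta)$, such that
\begin{equation}\label{early}
|Fe_1-\overline m|+|\nabla(Fe_1-\overline m)|\lesssim\Lambda^{-5/8}\qquad\text{for }t\le-5R/2 .
\end{equation}
At $t=0$, its axis converges to $\overline\cR(0,\bar y,0)e_3$ in $C^1(U_0)$, in the original variables.
\end{proposition}

\subsection{The equations on the two sides of the front}

In this section we use the coordinates $(\xi,y,t)$, and a prime denotes $\p_\xi$. The derivatives $\p_y$ and $\p_t$ at fixed $\xi$ are called \emph{tangential}. Put $\bar s=\ep t$. Then $\bar x=\ep\xi-\bar s$ modulo $L$. We treat $(\bar s,\bar y)\in\TT'$ and $\bar t$ as independent variables, so that
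\[
\p_t=\ep\p_{\bar s}+\ep^2\p_{\bar t},\qquad\p_y=\ep\p_{\bar y}.
\]

Ahead of the front, for $\xi\le0$, we set $m=\overline\cR F_0\Psi(v)$ and require
\begin{equation}\label{ahead}
\cE_{\overline\cR F_0}(v)=0 .
\end{equation}
Both $\Gamma$ and $\overline\cR p$ are free solutions, and $\Gamma-p=O(\theta)$. Hence $\cE_{\overline\cR F_0}(0)=O(\ep\theta)$.

Behind the front, for $\xi\ge0$, we set
\[
m=\cR\Gamma,\qquad\cR=\cR_0\,e^{[\br]}e^{\psi E},\qquad\cR_0=\overline\cR|_{\xi=0},\qquad\psi|_{\xi=0}=0 .
\]
Appendix \ref{app} shows that $m$ is a free solution provided that
\begin{equation}\label{behind}
\br'=\theta^{-1}\cN_1,\qquad\psi''-\psi'-\p_t\psi+\p_y^2\psi=\mathcal B+\theta^{-1}\cN_2 .
\end{equation}
The terms on the right have the following structure.
\begin{itemize}
\item $\mathcal B$ is an analytic function of $\br$ and of tangential derivatives of $\br$ and $\cR_0$. It does not involve $\psi$.
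\item $\cN_1$ and $\cN_2$ are polynomials in $e^{\pm i\psi}$, $\psi'$, $(1+k/\theta)^{-1}$, and tangential derivatives of $\br,\psi,\psi',\cR_0$. Here $k$ is the polynomial \eqref{k}. The coefficients are analytic in $\br$, and they are of the form $a(\theta,\xi)$, where $a$ is periodic in its first argument and has bounded derivatives.
\item All three terms vanish when $\psi'$ and the tangential derivatives vanish.
\end{itemize}

Finally, $m$ and $m'$ must be continuous at $\xi=0$. This is a condition
\begin{equation}\label{match}
(v,v')=\mathcal M\qquad\text{at }\xi=0,
\end{equation}
where $\mathcal M$ is analytic in $\br$, $k$ and $\overline\cR^{-1}\overline\cR'$. Its linearisation is
\[
v=\br\cdot\sN-i\,\br\cdot\sT,\qquad v'+i\beta v=k+i\,\br\cdot\Gamma .
\]
For given tangential frequencies, this is an isomorphism between $(\br,\psi')$ and $(v,v')$.

\subsection{The linearised problem}

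Let $\mathcal X$ be the space of triples $(v,\br,\psi)$ of functions of $\xi$, with $\psi(0)=0$ and with finite norm
\[
\sup_{\xi\le0}e^{-\xi/2}|(v,v',v'')|+\sup_{\xi\ge0}\Big(|\br|+e^{\xi/2}|\br'|+\frac{|(\psi,\psi',\psi'')|}{1+\xi}\Big).
\]
Let $\mathcal Y$ be the space of continuous sources for the four equations in \eqref{ahead}--\eqref{match}, with the respective sizes $e^{\xi/2}$, $e^{-\xi/2}$, $1$ and $1$. Linearise these equations at zero for constant $\overline\cR$, and replace $(\p_t,\p_y)$ by $(i\varsigma,i\eta)$. Call the result $\mathbf L(\varsigma,\eta)$. The real and imaginary parts of $v$ are complexified separately.

\begin{lemma}[\bf Solvability at every real frequency]\label{lem:freq}
The operator $\mathbf L(\varsigma,\eta)$ has a right inverse $\mathcal Y\to\mathcal X$, bounded uniformly for $(\varsigma,\eta)$ in bounded subsets of $\RR^2$.
\end{lemma}

\begin{proof}
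We first allow $\psi$ and its source to be $O(e^{\xi/4})$, and we call solutions with these bounds \emph{admissible}. In terms of $w=v/\theta$, the homogeneous equation on either side is $Pw=0$, where now $X=i\varsigma-\p_\xi$. Behind the front, $v$ has the components $(\br+\psi e_3)\cdot\sN$ and $-(\br+\psi e_3)\cdot\sT$.

\step{Step 1. The two half-lines:} At $-\infty$, the characteristic exponents of $P$ solve
\[
\frac{\mu^2-\eta^2}{1\pm i\beta}+\mu-i\varsigma=0 .
\]
Since $\re(\mu^2/(1\pm i\beta))\le(\re\mu)^2$, there is no root with $\re\mu=-1/2$.

At $+\infty$, the system for $(\br,\psi,\psi')$ has constant coefficients up to $O(e^{-\xi})$. Its exponents are $0$ and
\[
\mu_\pm=\tfrac12\pm\sqrt{\tfrac14+\eta^2+i\varsigma},\qquad\re\mu_-\le0,\quad\re\mu_+\ge1 .
\]
Exponential dichotomies persist under decaying perturbations \cite{Cop}. Hence each half-line problem has an admissible solution for every source. The condition $\psi(0)=0$ is obtained by adding a multiple of the trivial solution $(\br,\psi)=(-e_3,1)$.

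A homogeneous solution on $\RR_+$ is either admissible or asymptotic to a non-zero multiple of $e^{\mu_+\xi}(0,1,\mu_+)$. In the second case $|w|\gtrsim1$ near $+\infty$. Thus the admissible solutions form a hyperplane in the four-dimensional space of solutions, and this hyperplane contains all those with $w\in L^2(\RR_+)$.

\step{Step 2. Matching:} To realise every jump in \eqref{match}, we need a solution of $Pw=0$ on $\RR$ which is admissible on $\RR_-$ but not on $\RR_+$. For $(\varsigma,\eta)=0$, take $w=1$.

Let $(\varsigma,\eta)\ne0$. The computation \eqref{carleman} with $\varphi=0$ gives
\[
\|P^*z\|^2=\|P_sz\|^2+\|Xz\|^2+2\|\theta z_2\|^2,\qquad(P_sz)_1=(\p_\xi^2-\eta^2)z_1+\beta Xz_2 .
\]
So $\|P^*z\|$ controls $(\p_\xi^2-\eta^2)z_1$ and $(i\varsigma-\p_\xi)z_1$. These two symbols have no common real zero, and therefore $\|z_1\|+\|\theta z_2\|\lesssim\|P^*z\|$. By duality, $Pw=f$ has a solution in $L^2(\RR)$ for every compactly supported $f\in L^2$.

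Take a solution $w^1$ that is not admissible on $\RR_+$, and a cut-off $\chi$ equal to $0$ near $-\infty$ and to $1$ on $\RR_+$. Solve $Pw^2=P(\chi w^1)$ with $w^2\in L^2(\RR)$. Then $\chi w^1-w^2$ is the required solution.

\step{Step 3. Bounds:} In the admissible spaces, $\mathbf L(\varsigma,\eta)$ is now surjective, has a finite-dimensional kernel, and is norm-continuous in $(\varsigma,\eta)$. It therefore has locally uniformly bounded right inverses.

If the source is in $\mathcal Y$, the second equation in \eqref{behind} shows that $(\p_\xi-\mu_+)(\p_\xi-\mu_-)\psi$ is bounded. Integrating from $+\infty$, we see that $(\p_\xi-\mu_-)\psi$ is bounded. Integrating from $0$, we get $|\psi|\lesssim\xi$. This is the bound in $\mathcal X$.
\end{proof}

\subsection{Construction of the front}

\begin{proof}[\bf Proof of Proposition \ref{prop:erase}]
\step{Step 1. Galerkin approximation:} For a Banach space $B$, let $\cW(B)$ be the space of series
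\[
f=\sum_{\nu,j}f_{\nu,j}\,e^{i\nu\cdot(\bar s,\bar y)}\,\bar t^{\,j},\qquad\|f\|=\sum_{\nu,j}e^{r_0|\nu|}r_0^j\|f_{\nu,j}\|_B<\infty,
\]
where $\nu$ runs over the dual lattice of $\TT'$ and $j\ge0$. This norm is submultiplicative. Fix $r_0>0$ so small that $\overline\cR$ and all its derivatives belong to $\cW$. The same then holds for $\overline\cR(\ep\xi-\bar s,\bar y,\bar t)$, with coefficients bounded in $\xi$.

Let $\pi$ be the truncation to $|\nu|\le Mc$ and $j\le c/\sqrt{\log c}$, where the constant $M$ is chosen below. On the range of $\pi$, the operators $\ep\p_{\bar s}$ and $\ep\p_{\bar y}$ are bounded by $M$, and $\ep^2\p_{\bar t}$ has norm $o(\ep)$. In the left-hand side of \eqref{behind}, we multiply the term $\ep^2\p_{\bar t}\psi$ by a cut-off equal to $1$ for $\xi\le2R$ and to $0$ for $\xi\ge3R$. This term then has norm $o(\ep R)=o(1)$ from $\pi\cW(\mathcal X)$ to $\cW(\mathcal Y)$.

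For $V=(v,\br,\psi)$, write the system \eqref{ahead}--\eqref{match} as $\mathbf LV+\mathbf N(V)=0$. Here $\mathbf L$ acts on the mode $\nu$ as $\mathbf L(\ep\nu)$. In $\mathbf N$ we use Leibniz's rule, so that derivatives fall only on $V$ and $\overline\cR$.

The linearly growing unknown $\psi$ enters nonlinearly only in terms carrying the factor $\theta^{-1}$. Since $\sup_{\xi\ge0}e^{-\xi/2}(1+\xi)^n\le2^{n+1}n!$, the map $\mathbf N$ is analytic from a fixed small ball of $\pi\cW(\mathcal X)$ to $\cW(\mathcal Y)$. Derivatives of $\overline\cR$ in the scaled variables are $O(\ep)$, so
\[
\|\mathbf N(0)\|\lesssim\ep,\qquad\|\mathbf N'(V)\|\lesssim o(1)+\|V\| .
\]
Lemma \ref{lem:freq}, applied mode by mode, gives a bounded right inverse of $\mathbf L$ on $\pi\cW(\mathcal Y)$. We choose it to commute with complex conjugation. The contraction principle then yields a real $V=\pi V$ with
\[
\mathbf LV+\pi\mathbf N(V)=0,\qquad\|V\|\lesssim\ep .
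\]

\step{Step 2. Verification of (H1) and \eqref{early}:} Substitute $\bar s=\ep t$ and $\bar t=\ep^2t$. On $Q_1$ we have $|\bar t|\le4\lambda\ep$ and $\xi\le2R$. The error $(1-\pi)\mathbf N(V)$, with its first $\xi$-derivative and its tangential derivatives, is therefore
\[
O\Big(\Lambda^C\big(e^{-r_0Mc/2}+\ep^{\,c/(2\sqrt{\log c})}\big)\Big).
\]
For $M$ large, this is smaller than any prescribed power of $\Lambda^{-1}$. We call such errors negligible. The error in \eqref{match} is removed by adding to $v$ a negligible function supported in $-1\le\xi\le0$. The resulting map $m$ is in $W^{2,\infty}$, and $\cE(m)$ is negligible.

For $\xi\ge2$ take the frame $F=\cR F_0$. For $\xi\le1$ take $\overline\cR F_0$, followed by the shortest rotation that sends its first column to $m$. Interpolate between the two on $[1,2]$. Then $F=\overline\cR F_0(I+O(\ep))$ in $W^{2,\infty}(\xi\le2)$. This proves (H1). Estimate \eqref{early} follows from $|v|+|\nabla v|\lesssim e^{\xi/2}$.

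\step{Step 3. Verification of (H2):} On $0\le\xi\le2R$, the function $\psi$ is bounded in $\cW$. At real points, its tangential derivatives are $O(\ep^2(1+\xi))$ for all $\xi\ge0$. The second equation in \eqref{behind} gives $(\p_\xi-1)\psi'=O(\ep+\ep^2\xi)$. Integrating from $+\infty$, we obtain $\psi'=O(\ep)$ for $\xi\le2R$.

In the notation of Appendix \ref{app}, it follows that $k$, $\ba$, $\bd$ and their tangential derivatives are $O(\ep)$, and that $g$ and $g'$ are $O(\ep)$. Up to negligible errors, for $\xi\ge2$ and in the coordinates $(x,y,t)$,
\[
q_1=\theta+k,\quad q_2=O(\ep),\quad A_1=\beta+g,\quad A_2=\bd\cdot\Gamma,\quad A_0=\beta+g+\ba\cdot\Gamma .
\]
For $\xi\le2$, the $q_j$ and $A_j$ differ from those of $F_0$ by $O(\ep)$ in $W^{1,\infty}$. By \eqref{LF}, the operator $\theta^{-1}\cL_F\theta$ has the form in Lemma \ref{lem:inverse}, with
\[
B=2i(A_1-\beta,A_2),\qquad B_1=\chi_{\{\xi\ge2\}}(2k+k^2/\theta),
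\]
and $|B|+|\operatorname{div}B|+|B_0|+|B_1|\lesssim\ep=o(R^{-1/2})$. Case (a) gives (H2).

\step{Step 4. Verification of (H3):} For $R-2\le\xi\le2R$, the triple $Y=(\br,\psi,\psi')$ is a bounded solution of an ordinary differential equation in $\pi\cW(\RR^5)$ of the form
\[
Y'=\mathcal F(\xi,Y)+\theta^{-j}\mathcal F_j(\theta,\xi,Y),\qquad j=1 .
\]
The field $\mathcal F_j$ is periodic in its first argument. Both fields have derivatives bounded uniformly in $c$ near the orbit.

We apply classical averaging. Let $\Phi_j$ be a primitive, in the periodic variable, of $\mathcal F_j$ minus its mean. Since $\theta'=\theta$, the substitution $Y=\widetilde Y+\theta^{-j-1}\Phi_j(\theta,\xi,\widetilde Y)$ gives an equation of the same form with $j+1$ in place of $j$. After $N$ steps,
\[
Y=Z(\xi)+\theta^{-2}\Phi(\theta,\xi,Z(\xi)),
\]
where $Z$ has $N$ bounded derivatives and $\Phi$ has bounded derivatives. Let $\cS$ be the rotation $\cR$ computed from $Z$ instead of $Y$. Together with \eqref{F0as}, this gives (H3).

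Finally, $\cS e_3=\cR_0e^{[\br]}e_3+O(\theta^{-2})$, and the first derivatives of the error are $O(\theta^{-1})$. We have $\br=O(\ep)$ and $\br'=O(e^{-\xi/2})$ in $\cW$. At $t=0$, the axis therefore converges to $\cR_0e_3=\overline\cR(0,\bar y,0)e_3$ in $C^1(U_0)$.
\end{proof}

\section{Prescribing the axis}\label{sec:axis}

Every smooth map $f:\overline{U_0}\to\Sp$ is null-homotopic, because $\overline{U_0}$ is an annulus. Lift a null-homotopy to $SO(3)$ and subdivide it. For any $a\in\Sp$, this gives
\begin{equation}\label{factor}
f=e^{f_1[a_1]}\cdots e^{f_k[a_k]}\,a\qquad\text{on }\overline{U_0},
\end{equation}
with constant vectors $a_j$ and smooth real functions $f_j$ supported in $\{0<\bar x<L\}$.

\begin{proposition}[\bf Modulation of the axis]\label{prop:axis}
Let $f:\overline{U_0}\to\Sp$ be smooth, let $\varepsilon>0$, and let $R=c^{3/2}$. For every $N$ there is a family of frames satisfying \textup{(H1)--(H3)}, with $C_0=C_0(\beta)$, such that $F=F_0(x+t)$ for $t\le-1$. At $t=0$ and for $c$ large, its axis is within $\varepsilon$ of $f$ in $C^1(U_0)$, in the original variables.
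\end{proposition}

\begin{proof}
Put
\[
h=e^{c-R},\qquad\rho=\frac1{2h\theta},\qquad s=\frac th,\qquad\zeta=\rho+is .
\]
Then $e^{Cc}=\Lambda^{o(1)}$ and $h=\Lambda^{-1+o(1)}$. On $Q_1\cap\{t\ge-1\}$ we have $e^{-(L+2)c}\le\rho\le e^{2-c}$.

We look for functions of $(\vartheta,\rho,y,s)$, periodic in $\vartheta$ and defined for $e^{-(L+2)c}\le\rho\le1$ and $s\le0$, to be evaluated at $\vartheta=\theta$. On these functions,
\[
\p_x=\theta\p_\vartheta-\rho\p_\rho,\qquad\p_t=\p_x+2\rho\theta\,\p_s,\qquad\theta=(2h\rho)^{-1}.
\]
Let $\mathcal C$ be the class of those functions for which, for some $\kappa>0$, every derivative is $O(e^{Cc+\kappa s})$. The constant $C$ may depend on the derivative.

\step{Step 1. A holomorphic axis:} Use \eqref{factor} with $a=e_3$. Approximate each $f_j$ in $C^1(\overline{U_0})$ by a real polynomial $P_j(\bar x,\bar y)$ in $\bar x$, with coefficients smooth in $\bar y$. The rotations $e^{z[a_j]}$ extend to a group of M\"obius maps $\Phi_j^z$ of $\Sp$, holomorphic in $z\in\CC$. Define
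\[
n=\Phi_1^{z_1}\circ\dots\circ\Phi_k^{z_k}(e_3),\qquad z_j=P_j(-1-\ep\log2\zeta,\ \ep y)\,e^{-i\zeta}.
\]
Then $n-e_3\in\mathcal C$, and $n$ is holomorphic in $\zeta$:
\begin{equation}\label{CR}
\p_\rho n+n\times\p_sn=0 .
\end{equation}
At $t=0$ we have $-1-\ep\log2\rho=\bar x$, and $e^{-i\rho}\to1$ in $C^1(U_0)$. So $n$ is as close to $f$ as required. Moreover,
\[
|z_j|\lesssim e^{s/2},\qquad|\p_\rho n|+|\p_sn|\lesssim(1+\ep/|\zeta|)e^{s/2},\qquad|\p_yn|\lesssim\ep\,e^{s/2}.
\]

Let $\cS_1$ solve $\p_s\cS_1=[\ba]\cS_1$, with $\ba=n\times\p_sn$ and $\cS_1\to I$ as $s\to-\infty$. Then $\cS_1e_3=n$ and $\cS_1-I\in\mathcal C$. Define $\bp$ by $\p_\rho\cS_1=[\bp]\cS_1$. The part of $\bp$ normal to $n$ has length $|\p_\rho n|$. The identity $\p_s\bp-\p_\rho\ba=\ba\times\bp$ gives $|\p_s(\bp\cdot n)|\lesssim|\p_sn||\p_\rho n|$, and hence $|\bp\cdot n|\lesssim1+\ep^2/\rho$. The same argument applies to $\p_y\cS_1$. Thus, for $\rho\le e^{2-c}$,
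\begin{equation}\label{small}
\rho|\bp|+\rho|\ba|+|\p_y\cS_1|\lesssim\ep .
\end{equation}

\step{Step 2. Correctors:} We seek $m=\cS e^{\vartheta E}\widetilde F\,\Psi(v)$. Its \emph{residual} is $\theta^{-2}\cE_{\cS e^{\vartheta E}\widetilde F}(v)$, which vanishes for $\cS=I$ and $v=0$. Let $(\mathsf m,\mathsf t,n)$ be the columns of $\cS_1e^{\vartheta E}$. For $\cS=\cS_1$ and $v=0$, only the terms $2\p_x\cS_1\,\p_x\Gamma$ and $b\,\p_t\cS_1\,\Gamma$ contribute at leading order. The residual is $-4\rho^2h\,\mathcal K(\bp,\ba)$ modulo $h^2\mathcal C$, where
\[
\mathcal K(\bp,\ba)=\ba\cdot n+\beta\,\ba\cdot\mathsf t+i\big(\mathsf m\cdot(\bp+n\times\ba)+\beta\,\ba\cdot n\big).
\]

Adding $h^jv_j$ to $v$, with $v_j\in\mathcal C$, changes the residual by $h^j(\p_\vartheta^2+\Pi)v_j$ modulo $h^{j+1}\mathcal C$. A function is in the range of $\p_\vartheta^2+\Pi$ if its real part has zero mean and its imaginary part has no first harmonic. For $\mathcal K(\bp,\ba)$, these conditions are $\ba\cdot n=0$ and $(\bp+n\times\ba)\times n=0$. They hold by the definition of $\ba$ and by \eqref{CR}. So we can choose $v_1\in\mathcal C$ for which the residual is in $h^2\mathcal C$. By \eqref{small}, for $\rho\le e^{2-c}$,
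\begin{equation}\label{v1}
\theta h\,(|v_1|+|\p_\vartheta v_1|)\lesssim\ep .
\end{equation}

Suppose now that the residual is $h^jr$, with $r\in\mathcal C$ and $j\ge2$. Multiply $\cS$ on the left by $\exp(h^{j-1}[\br])$, where $\br\in\mathcal C$ is independent of $\vartheta$, and add $h^jv_j$ to $v$. Constant rotations are symmetries, so only derivatives of $\br$ contribute. The new residual is
\[
h^j\big(r-4\rho^2\mathcal K(\p_\rho\br,\p_s\br)+(\p_\vartheta^2+\Pi)v_j\big)\qquad\text{modulo }h^{j+1}\mathcal C .
\]
The solvability conditions for $v_j$ prescribe, as elements of $\mathcal C$, the scalar $n\cdot\p_s\br$ and the part of $\p_\rho\br+n\times\p_s\br$ normal to $n$.

The image $\mathbf e$ of $e_1\in T_{e_3}\Sp$ under the differential of $\Phi_1^{z_1}\circ\dots\circ\Phi_k^{z_k}$ is a holomorphic section of $n^*T\Sp$, and $|\mathbf e|$ is comparable to $1$. Write $\br=r_\parallel n+r_\perp\mathbf e$, with $r_\parallel$ real and $r_\perp$ complex. By \eqref{CR}, the second condition does not involve $r_\parallel$, and it reads
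\[
(\p_\rho+i\p_s)r_\perp=g\in\mathcal C .
\]
Extend $g$ smoothly, with support in a slightly larger half-strip. Multiply it by $e^{i\kappa\zeta/2}$, take the Cauchy transform, and divide by the same factor. This gives a solution $r_\perp\in\mathcal C$. The first condition then determines $\p_sr_\parallel\in\mathcal C$, and we integrate from $s=-\infty$. By induction, the residual can be put in $h^J\mathcal C$ for any $J$.

\step{Step 3. Verification of (H1)--(H3):} Take $F=\cS e^{\theta E}\widetilde F\,O(v)$, where $O(v)$ is the shortest rotation sending $e_1$ to $\Psi(v)$. For $-1\le t\le-1/2$, the quantities $\cS-I$ and $v$ are smaller than every power of $\Lambda^{-1}$, together with their derivatives. We cut them off there, so that $F=F_0$ for $t\le-1$. For $J$ large, (H1) and (H3) hold, and also $|D_1\cE_F(0)|\le\Lambda^{-1}$. The axis is $n+O(he^{Cc})$ in $C^1$.

For (H2), we conjugate by $q_1$. Translation invariance gives $\cL_Fq_1=D_1\cE_F(0)$. By \eqref{LF},
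\[
q_1^{-1}\cL_F(q_1w)=\Delta w-b\p_tw+2\sum_{j=1}^2\frac{D_jq_1}{q_1}\p_jw+\Big(|q_1|^2+q_2^2\,\frac{\bar q_1}{q_1}\Big)\Pi w+\frac{D_1\cE_F(0)}{q_1}\,w .
\]
For $t\le-1$ this is $Pw$. For $t\ge-1$, estimates \eqref{small} and \eqref{v1} give
\[
\big||q_1|-\theta\big|+|q_2|\lesssim\ep,\qquad|q_0-q_1|+|D_1q_2|+|D_2q_2|\lesssim\ep\theta .
\]
Indeed, the later correctors contribute $O(he^{Cc})$ to the first sum and $O(e^{Cc})$ to the second. Now $D_1q_1=\cE_F(0)+bq_0-D_2q_2$ and $D_2q_1=D_1q_2$. Hence $D_1q_1/q_1=b+O(\ep)$ and $D_2q_1/q_1=O(\ep)$. Case (b) of Lemma \ref{lem:inverse} gives (H2).
\end{proof}

\section{Proofs of main results}\label{sec:proofs}

From now on all norms and times refer to the original variables, unless the scaled time $t$ is named.

\begin{proof}[\bf Proof of Theorem \ref{thm:global}]
The degree is continuous on $H^1(\TT^2;\Sp)$, so (2) implies (1). Assume (1), and let $\delta=\delta_0/(4+\delta_0)$.

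\step{Step 1. One passage of the front:} Let $F$ be given by Proposition \ref{prop:erase} or Proposition \ref{prop:axis}, with $N$ as in Proposition \ref{prop:collapse}. Let $m^\flat$ be the background, which is the constant $p$ in the second case. Let $m$ be the free solution given by Proposition \ref{prop:collapse}.

For $t\le-5R/2$, the difference $m-m^\flat$ and its scaled gradient are $O(\Lambda^{-5/8})$. Both maps are free solutions with bounded scaled gradient, so interior estimates give the same bound for all scaled derivatives. Undoing the scaling costs only powers of $c$. With $t_c=11R\ep^2/4$, we get
\[
\|m-m^\flat\|_{C^2(U_0\times[-t_c,\,-t_c+\ep])}\le\Lambda^{-1/2}=e^{-R/2}.
\]
In particular, $m$ has a frame on this set whose $C^2$ norm is bounded in terms of the background alone. Suppose that $R/c$ exceeds a constant depending on the background. This holds for $\lambda$ large in the first case, and for $c$ large in the second. Lemma \ref{lem:local}, applied to $m$ with $T=\ep$, gives $m^\flat(-t_c)\leadsto m(-t_c+\ep)$. Hence
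\begin{equation}\label{pass}
m^\flat(-t_c)\leadsto m(0)\quad\text{in time }t_c,\qquad t_c\to0 .
\end{equation}
Interpolating the two final bounds in Proposition \ref{prop:collapse}, we also obtain
\begin{equation}\label{holder}
\|m(0)-\cS e_3\|_{C^\delta(U_0)}\lesssim\Lambda^{-\delta_0(1-\delta)+3\delta}=\Lambda^{-\delta}\to0 .
\end{equation}

\step{Step 2. From any state to a constant:} Let $f$ be smooth, and let $0<\tau\le1$. We claim that $f\leadsto p$ in time $2\tau$. Let $\varepsilon$ be the radius given by Lemma \ref{lem:local} for the constant solution $e_3$ and the time $\tau$.

By \eqref{factor}, $f=\cR^0p$ on $U_0$, where $\cR^0:\TT'\to SO(3)$ is smooth and equals $I$ near $\{\bar x=0\}$. Let $m^\flat$ be the free solution on $\TT'$ that starts from $\cR^0p$ at time $-\tau_1$, where $\tau_1<\tau$ is small. By (K2), it is analytic near time $0$.

Fix a unit vector $p'\perp p$, and approximate $\cR^0p'$ in $C^1$ by a trigonometric polynomial. Project this polynomial onto $(m^\flat)^\perp$ and normalise it. Let $\overline\cR$ be the rotation that sends $p$ to $m^\flat$ and $p'$ to the resulting vector. Then $\overline\cR$ is analytic. If $\tau_1$ is small and the approximation is good, $\overline\cR(0,\cdot,0)e_3$ is within $\varepsilon/2$ of $e_3$ in $C^\delta$.

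Follow $m^\flat$ until time $-t_c$, and then apply Step 1 with Proposition \ref{prop:erase}. For $c$ large, \eqref{pass} and \eqref{holder} show that we reach, in time $\tau_1$, a state within $\varepsilon$ of $e_3$ in $C^\delta(U_0)$. By Lemma \ref{lem:local}, we then reach $e_3$, and we can remain there. Rotation invariance gives the claim.

\step{Step 3. From a constant to any trajectory:} Let $\overline m$ be a smooth free solution on $\TT^2\times[t_1-\tau,t_1]$. It has a smooth frame over the annulus $\overline{U_0}$. Let $\varepsilon$ be the corresponding radius in Lemma \ref{lem:local}. Apply Proposition \ref{prop:axis} with $f=\overline m(t_1-\tau)$ and with a sufficiently small tolerance. By Step 1, we can go from $p$ to a state within $\varepsilon$ of $f$ in $C^\delta(U_0)$, in a time $t_c<\tau$. Waiting at $p$ beforehand, we conclude that $p\leadsto\overline m(t_1)$ in time $2\tau$.

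\step{Step 4. Conclusion:} Choose $\tau$ so small that $6\tau<T$, $2\tau<T-T_0$, and the free solution $m^0$ issued from $m_0$ exists on $[0,\tau]$. By (K1), $m^0(\tau)$ is smooth. Steps 2 and 3, with a pause at $p$, give $m^0(\tau)\leadsto\overline m(T-\tau)$ in time $T-2\tau$. The degrees agree, so Lemma \ref{lem:fill} provides the control.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:local}]
Take for $\mathcal A$ a disc, and for $U$ the complement of a smaller closed disc. Let $\tau=\min(T/3,1)$. The solution $\overline m$ has a smooth frame on $\overline U\times[\tau,T]$. By (K1), if $\varepsilon$ is small, the free solutions $m$ and $m'$ issued from $m_0$ and $m_0'$ exist on $[0,T]$ and are as close as we wish to $\overline m$ in $C^2(\TT^2\times[\tau,T])$. They therefore have the same degree, and $m'$ has a frame with a uniform $C^2$ bound. Lemma \ref{lem:local} gives $m(\tau)\leadsto m'(2\tau)$ in time $\tau$, and Lemma \ref{lem:fill} concludes the proof.
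\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor:circle}]
Take for $\mathcal A$ an interval in $\omega$. Then $\Sigma$ is an interval, which lifts to $\RR$. In one dimension the equation is subcritical in $H^1$, so free solutions are smooth for $t>0$. The proof of Theorem \ref{thm:global} applies with the variable $y$ omitted. The extension in Lemma \ref{lem:fill} always exists, because $\Sp$ is simply connected.
\end{proof}

\appendix
\section{Derivation of the system (\ref{behind}) behind the front}\label{app}

In the coordinates $(\xi,y,t)$, the free equation is $D_\xi m'-bm'=b\,\p_tm-D_y\p_ym$. Let $m=\cR\Gamma$, $[\ba]=\cR^{-1}\p_t\cR$ and $[\bd]=\cR^{-1}\p_y\cR$. In the frame $\cR F_0$, the right-hand side is $f_1+if_2$, with
\begin{align*}
f_1&=(\ba-\p_y\bd)\cdot\sN+\beta\,\ba\cdot\sT-(\bd\cdot\Gamma)(\bd\cdot\sT),\\
f_2&=-(\ba-\p_y\bd)\cdot\sT+\beta\,\ba\cdot\sN-(\bd\cdot\Gamma)(\bd\cdot\sN).
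\end{align*}
Suppose that $\cR^{-1}\cR'=[k\sN+g\Gamma]$. By \eqref{F0}, we have $q_1=\theta+k$ and $A_1=\beta+g$. The left-hand side is then $k'-k+i(\theta+k)g$. So $m$ is a free solution if
\begin{equation}\label{sys}
\cR^{-1}\cR'=[k\sN+g\Gamma],\qquad g=\frac{f_2}{\theta+k},\qquad k'-k=f_1 .
\end{equation}

Since $\Gamma'=\theta\sT$, the last two terms of $f_1$ are removed by setting
\begin{equation}\label{k}
k=\psi'+\theta^{-1}\Theta,\qquad\Theta=\beta\,\ba\cdot\Gamma-\tfrac12(\bd\cdot\Gamma)^2 .
\end{equation}
Write $\cR=\cR_1e^{\psi E}$, with $\cR_1=\cR_0e^{[\br]}$, and identify skew matrices with vectors. The system \eqref{sys} becomes
\begin{align*}
\cR_1^{-1}\cR_1'&=e^{\psi E}\big(\psi'(\sN-e_3)+\theta^{-1}\Theta\sN+g\Gamma\big),\\
\psi''-\psi'&=(\ba-\p_y\bd)\cdot\sN+\theta^{-1}\big(2\Theta-\beta\,\ba'\cdot\Gamma+(\bd\cdot\Gamma)(\bd'\cdot\Gamma)\big).
\end{align*}
We eliminate $\ba'$ and $\bd'$ by the identities
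\[
\ba'=\p_t\mathbf w+\ba\times\mathbf w,\qquad\bd'=\p_y\mathbf w+\bd\times\mathbf w,\qquad\mathbf w=k\sN+g\Gamma .
\]
The vector $\cR_1^{-1}\cR_1'$ is $\br'$ multiplied by an invertible analytic matrix function of $\br$. By \eqref{F0as}, $\sN-e_3=O(\theta^{-1})$. Finally,
\[
(\ba-\p_y\bd)\cdot e_3=\p_t\psi-\p_y^2\psi+\mathcal B,\qquad\mathcal B=e_3\cdot\big(\cR_1^{-1}\p_t\cR_1-\p_y(\cR_1^{-1}\p_y\cR_1)\big).
\]
This gives \eqref{behind}, with the stated structure. If \eqref{behind} holds only up to an error, the same computation bounds $\cE(m)$ by $\Lambda^C$ times this error and its first derivatives.

\begin{thebibliography}{99}

\bibitem{An} S.~Angenent. Nonlinear analytic semiflows. \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 115:91--107, 1990.

\bibitem{CL} E.~A. Coddington and N.~Levinson. \emph{Theory of Ordinary Differential Equations}. McGraw--Hill, 1955.

\bibitem{Cop} W.~A. Coppel. \emph{Dichotomies in Stability Theory}. Lecture Notes in Mathematics 629, Springer, 1978.

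\bibitem{Cor} J.-M. Coron. \emph{Control and Nonlinearity}. American Mathematical Society, 2007.

\bibitem{CKX} J.-M. Coron, J.~Krieger, and S.~Xiang. Wave maps from circle to Riemannian manifold: global controllability is equivalent to homotopy. Preprint, 2025.

\bibitem{CX} J.-M. Coron and S.~Xiang. Global controllability to harmonic maps of the heat flow from a circle to a sphere. arXiv:2402.08990.

\bibitem{ES} J.~Escher and G.~Simonett. Analyticity of solutions to fully nonlinear parabolic evolution equations on symmetric spaces. \emph{J. Evol. Equ.}, 3:549--576, 2003.

\bibitem{FGT} E.~Fern\'andez-Cara, M.~Gonz\'alez-Burgos, and L.~de Teresa. Controllability of linear and semilinear non-diagonalizable parabolic systems. \emph{ESAIM Control Optim. Calc. Var.}, 21:1178--1204, 2015.

\bibitem{Fu} X.~Fu. Null controllability for the parabolic equation with a complex principal part. \emph{J. Funct. Anal.}, 257:1333--1354, 2009.

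\bibitem{FI} A.~V. Fursikov and O.~Yu. Imanuvilov. \emph{Controllability of Evolution Equations}. Seoul National University, 1996.

\bibitem{GH} B.~Guo and M.-C. Hong. The Landau--Lifshitz equation of the ferromagnetic spin chain and harmonic maps. \emph{Calc. Var. Partial Differential Equations}, 1:311--334, 1993.

\bibitem{GL1} S.~Guti\'errez and A.~de Laire. Self-similar solutions of the one-dimensional Landau--Lifshitz--Gilbert equation. arXiv:1409.2340.

\bibitem{GL2} S.~Guti\'errez and A.~de Laire. Self-similar shrinkers of the one-dimensional Landau--Lifshitz--Gilbert equation. arXiv:2002.06858.

\bibitem{Ha} P.~Harpes. Uniqueness and bubbling of the 2-dimensional Landau--Lifshitz flow. \emph{Calc. Var. Partial Differential Equations}, 20:213--229, 2004.

\bibitem{JT} C.~Jiao and H.~M. Tai. Local exact controllability of Landau--Lifshitz--Gilbert equation. arXiv:2606.18980.

\bibitem{Liu} Y.~Liu. Control of harmonic map heat flow with an external field. Preprint, 2018.

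\bibitem{LW} Q.~L\"u and Y.~Wang. Small-time global exact controllability to trajectories for the one-dimensional cubic heat equation. arXiv:2612.36364.

\bibitem{MFH} D.~Mukherjee, K.~Fahim, and E.~Hausenblas. Sphere constraints and harmonic map flow: controllability and reachability by low-mode forcing. arXiv:2607.05687.

\bibitem{St} M.~Struwe. On the evolution of harmonic mappings of Riemannian surfaces. \emph{Comment. Math. Helv.}, 60:558--581, 1985.

\bibitem{Xi} S.~Xiang. Controlled harmonic map heat flow and blow-up from the disk to the sphere. arXiv:2609.10129.

\end{thebibliography}

\end{document}
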